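\documentclass[11pt, letterpaper]{article}
\usepackage{fullpage}
\usepackage{amsthm,amsmath,amssymb}
\usepackage{times}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{fact}[thm]{Fact}
\newtheorem{remark}[thm]{Remark}

\newcommand\E{\mathop{\mathbb{E}}}
\newcommand\eps{\varepsilon}
\newcommand\Cov{\mathrm{Cov}}
\newcommand\NS{\mathrm{NS}}
\newcommand\fy{f_{\mathsf{yes}}}
\newcommand\fn{f_{\mathsf{no}}}
\renewcommand\geq{\geqslant}
\renewcommand\leq{\leqslant}

\title{The Query Complexity of Monotonicity Testing at Distance Close to $1/2$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We show that for every $2^{-n}\leq\gamma\leq 1/4$, the number of queries needed to distinguish monotone functions $f\colon\{0,1\}^n\to\{0,1\}$ from functions that are $(1/2-\gamma)$-far from monotone is
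\[
\gamma\sqrt n+\Big(\frac{n}{\log(1/\gamma)}\Big)^{1/4},
\]
up to factors polylogarithmic in $n$. The lower bound holds for two-sided, adaptive testers, and the upper bound is attained with one-sided error. Thus the complexity falls linearly with $\gamma$ until $\gamma=n^{-1/4}$, and then stays at $\tilde\Theta(n^{1/4})$ for every polynomially small $\gamma$.

This strengthens a result of [Minzer, arXiv:2512.13566], who proved a lower bound of $n^{1/2-o(1)}$ at one constant distance, by amplifying distance $\eps$ to a constant with blow-up $2^{O(1/\eps)}$. We also amplify distance $\eps$ to $1/2-\gamma$ with blow-up $O(\log^2(1/\gamma)/(\eps\gamma)^2)$, which is optimal for amplification by composition.
\end{abstract}

\section{Introduction}
Order $\{0,1\}^n$ coordinatewise, and call $f\colon\{0,1\}^n\to\{0,1\}$ monotone if it preserves this order. We write $\eps(f)$ for the least fraction of values of $f$ that must be changed to make it monotone. Constant functions are monotone, so $\eps(f)\leq 1/2$. An $\eps$-tester is a randomized algorithm with oracle access to $f$ that accepts with probability at least $2/3$ when $f$ is monotone, and rejects with probability at least $2/3$ when $\eps(f)\geq\eps$. It is one-sided if it never rejects a monotone function, and non-adaptive if it chooses all of its queries in advance. Let $Q(n,\eps)$ be the least number of queries made by an $\eps$-tester, where adaptivity and two-sided error are both allowed.

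The first tester, due to~\cite{GGLRS}, makes $O(n/\eps)$ queries. After progress in~\cite{CS,CST}, the bound $\tilde O(\sqrt n/\eps^2)$ was reached in~\cite{KMS}. For non-adaptive testers and constant $\eps$, nearly matching lower bounds appear in~\cite{FLNRRS} for one-sided error and in~\cite{CDST,CWX} for two-sided error. For adaptive testers the exponent in the lower bound rose from $1/4$ in~\cite{BB} to $1/3$ in~\cite{CWX}, and then to $1/2-c$ in~\cite{CCCPS}, at a distance that vanishes with $c$. Minzer~\cite{Min} removed this dependence by amplifying distance $\eps$ to a constant, at the price of a factor $2^{O(1/\eps)}$ in both the dimension and the number of queries.

\begin{thm}[\cite{Min}]\label{thm:old}
There is a constant $\delta>0$ such that $Q(n,\delta)\geq n^{1/2-o(1)}$.
\end{thm}

The argument of~\cite{Min} can reach any $\delta<\frac{\ln 2}{2}$, and that paper raises the possibilities of taking $\delta$ close to $1/2$ and of making the blow-up polynomial. This leads one to ask how hard testing remains as the distance tends to its largest possible value. Our main result answers this question at every rate of convergence. Throughout, the notation $\tilde\Theta$, $\tilde O$, $\tilde\Omega$ hides only fixed powers of $\log n$, and is uniform in $\gamma$.

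\begin{thm}\label{thm:main}
For all $n\geq 2$ and $2^{-n}\leq\gamma\leq 1/4$,
\[
Q\Big(n,\frac12-\gamma\Big)=\tilde\Theta\left(\gamma\sqrt n+\Big(\frac{n}{\ln(1/\gamma)}\Big)^{1/4}\right).
\]
The upper bound is achieved by a one-sided tester.
\end{thm}

In particular, Theorem~\ref{thm:old} holds with $\delta=1/2-o(1)$, and $n^{1/2-o(1)}$ queries are necessary exactly when $\gamma=n^{-o(1)}$. Smaller values of $\gamma$ allow a polynomial saving, but the saving stops at $\gamma=n^{-1/4}$. For instance, distance $1/2-n^{-100}$ is as hard as distance $1/2-n^{-1/4}$, up to logarithmic factors. The exponent drops below $1/4$ only when $\gamma=2^{-n^{\Omega(1)}}$.

We prove Theorem~\ref{thm:main} by a direct construction. Separately, we obtain an amplification lemma with both of the features asked for in~\cite{Min}. For $T\colon\{0,1\}^k\to\{0,1\}$, write $T\circ F$ for the function $T(F(x(1)),\dots,F(x(k)))$ on $k$ disjoint blocks of variables. Call a monotone $T$ an \emph{$(\eps,\gamma)$-amplifier} if $\eps(T\circ F)\geq 1/2-\gamma$ for every $F$ with $\E F=1/2$ and $\eps(F)\geq\eps$.

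\begin{lemma}\label{lem:amp}
For all $\eps,\gamma\in(0,1/4]$ there are $k=O\big(\ln^2(1/\gamma)/(\eps\gamma)^2\big)$ and a deterministic transformation taking $f\colon\{0,1\}^n\to\{0,1\}$ to $f'\colon\{0,1\}^{k(n+2)}\to\{0,1\}$, such that:
\begin{enumerate}
\item Each value of $f'$ can be computed with at most $k$ queries to $f$.
\item Monotone functions are mapped to monotone functions.
\item Whenever $\eps(f)\geq\eps$, we have $\eps(f')\geq 1/2-\gamma$.
\end{enumerate}
Moreover, for $\eps$ and $\gamma$ below an absolute constant, the least arity of an $(\eps,\gamma)$-amplifier is $\Theta\big(\ln^2(1/\gamma)/(\eps\gamma)^2\big)$.
\end{lemma}

\paragraph{Techniques.}
Our hard functions are ORs of many random monotone CNFs, which we call cells. A cell is satisfied with only polynomially small probability. As a result, knowing that it contains certain points does not help an algorithm to find distant points in it. In the far functions each cell is also intersected with a short negative term, and the algorithm must move a long way inside cells to detect these terms. If the drift of the function across the middle layers is $\beta$, this takes about $\beta\sqrt n$ queries and the distance is $1/2-O(\beta)$. We can remove this $O(\beta)$ deficit by changing $f$ on a random $O(\beta)$ fraction of the points, and the change takes about $1/\beta$ queries to notice. The two bounds meet at $n^{1/4}$.

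Random DNFs go back to Talagrand~\cite{Tal}. They were brought to monotonicity testing in~\cite{BB}, and combined with random clauses in~\cite{CWX,CCCPS}. A hidden split of the variables into two roles was used in~\cite{PRW,CDLNS}.

For the upper bound, we show that either a random comparable pair is often a violation, or the noise sensitivity of $f$ at a suitable rate $\delta$ is well below $\sqrt\delta$. This is the threshold familiar from~\cite{Bou,KO}. In the second case we run the bisection test of Chakrabarty and Seshadhri~\cite{CS19}. Their analysis, which builds on the notion of persistence from~\cite{KMS}, needs a bound on the total influence. We have no such bound, and instead apply directed isoperimetry to a smoothed copy of $f$.

The proof of Lemma~\ref{lem:amp} keeps the composition framework of~\cite{Min}. It analyzes this framework through expected bias, as in O'Donnell's hardness amplification~\cite{OD}, and uses a noise sensitive DNF as in~\cite{Tal,MO}. A related link between noise sensitivity and distance from monotonicity appears in~\cite{BB}.

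\begin{remark}
Adaptivity is needed for the one-sided upper bound, by the argument of~\cite{FLNRRS}. Let $L=\sqrt{n\ln(1/\gamma)}$, and let $f_i(x)$ equal $1-x_i$ when $||x|-n/2|\leq L+1$, and the majority of $x$ otherwise. Then $\eps(f_i)\geq 1/2-\gamma$. A one-sided tester can reject $f_i$ only if it queries two comparable points of this band that differ at $i$. Taking a spanning forest of the comparable pairs shows that $q$ fixed queries do so for only $O(qL)$ indices $i$. Hence non-adaptive one-sided testers need $\Omega(\sqrt{n/\ln(1/\gamma)})$ queries, and for $\gamma\leq n^{-1/4}$ adaptivity gives a quadratic saving, up to logarithmic factors.
\end{remark}

\begin{remark}
We do not determine the logarithmic factors in Theorem~\ref{thm:main}. For fixed $\gamma$ our lower bound is $\Omega(\sqrt n/\log^2n)$, and we leave open whether $\Omega(\sqrt n)$ holds. The optimality in Lemma~\ref{lem:amp} concerns compositions only. All of our bounds count queries rather than running time.
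\end{remark}

\section{Preliminaries}
We assume that $n$ is larger than an absolute constant. We write $|x|$ for Hamming weight, $\bar x$ for the complement of $x$, and $x^{\oplus i}$ for $x$ with its $i$th bit flipped. Points are uniformly distributed unless stated otherwise.

\subsection{Violating Pairs and Distance from Monotonicity}
A pair $x<y$ is \emph{violating} if $f(x)=1$ and $f(y)=0$. It is a \emph{violating edge} if, in addition, $|x\oplus y|=1$. The following is~\cite[Corollary 2]{FLNRRS} combined with K\H{o}nig's theorem; see~\cite{Min}.

\begin{lemma}\label{lem:match}
The maximum number of disjoint violating pairs of $f$ is $\eps(f)2^n$.
\end{lemma}

We will use Harris's inequality~\cite{Har}: increasing functions of independent real random variables are nonnegatively correlated. A function $g$ is \emph{anti-monotone} if $1-g$ is monotone.

\begin{fact}\label{fact:anti}
If $g$ is anti-monotone and $\E g=p$, then $\eps(g)\geq\min(p,1-p)$.
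\end{fact}
\begin{proof}
By Harris's inequality, a monotone function of mean $p'$ disagrees with $g$ with probability at least $p+p'-2pp'\geq\min(p,1-p)$.
\end{proof}

\begin{fact}\label{fact:cov}
Suppose that $\eps(f)\geq 1/2-\gamma$. If $\psi\colon\{0,1\}^n\to\mathbb R$ is increasing and takes values in an interval of length $W$, then $\Cov(f,\psi)\leq\gamma W$.
\end{fact}
\begin{proof}
Comparing $f$ with the constant functions shows that $\sigma=\E f-1/2$ has $|\sigma|\leq\gamma$. For a monotone Boolean $g$,
\[
\tfrac12-\gamma\leq\Pr[f\neq g]=\tfrac12+\sigma(1-2\E g)-2\Cov(f,g),
\]
so $\Cov(f,g)\leq\gamma$. Now integrate over the level sets of $\psi$.
\end{proof}

We also need the robust directed isoperimetric inequality of~\cite[Theorem 1.9]{KMS}, in the sharpened form proved in~\cite{PRW}.

\begin{thm}\label{thm:kms}
Assign each violating edge of $f$ to one of its endpoints in an arbitrary way, and let $s(x)$ be the number of edges assigned to $x$. Then $\E_x\sqrt{s(x)}\geq\Omega(\eps(f))$.
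\end{thm}

\subsection{Random DNFs}
A \emph{Poisson process} with intensity $\nu$ on a finite set is a random multiset in which the multiplicities of the elements $\omega$ are independent Poisson variables with means $\nu(\omega)$.

Fix $b\leq m$. A \emph{random DNF of width $b$ and density $a$} is the anti-monotone function $D(v)=\bigvee_B 1_{v_B=0}$ on $\{0,1\}^m$, where $B$ ranges over a Poisson process on the $b$-subsets of $[m]$ with uniform intensity of total mass $a2^b$. For a uniformly random $b$-subset $B$, put
\[
\theta(v)=2^b\Pr_B[v_B=0],\qquad\text{so that}\qquad\Pr_D[D(v)=0]=e^{-a\theta(v)}.
\]

\begin{fact}\label{fact:theta}
We have $\E\theta=1$ and $\mathrm{Var}\,\theta\leq e^{b^2/m}-1$. If $||v|-m/2|\leq t$, where $t\geq b$ and $bt=o(m)$, then $|\theta(v)-1|=O(bt/m)$.
\end{fact}
\begin{proof}
The mean is immediate. For independent $B,B'$ we have
\[
\E\theta^2=\E 2^{|B\cap B'|}=\sum_{J\subseteq[b]}\Pr[J\subseteq B']\leq(1+b/m)^b.
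\]
Finally, $\theta(v)=\prod_{i=0}^{b-1}\frac{2(m-|v|-i)}{m-i}$, and each factor is $1\pm O(t/m)$.
\end{proof}

\begin{fact}\label{fact:conc}
Let $a\leq 1$, $b^2\leq m$ and $0<t\leq 1$. With probability at least $1-4\exp(-t^22^b/4)$,
\[
\big|\E_vD(v)-(1-e^{-a})\big|\leq 2t+O(b/\sqrt m+2^{-b}).
\]
\end{fact}
\begin{proof}
Generate $D$ by taking the first $N\sim\mathrm{Poisson}(a2^b)$ sets of an i.i.d.\ sequence. Let $D_0$ use the first $N_0=\lfloor a2^b\rfloor$ sets instead. Each set affects the mean by at most $2^{-b}$. By the Poisson tail bound, $|\E_vD-\E_vD_0|\leq t+2^{-b}$ except with probability $2\exp(-t^22^b/4)$. By McDiarmid's inequality, except with probability $2\exp(-2t^22^b)$, the mean of $D_0$ is within $t$ of $1-\E_v(1-2^{-b}\theta(v))^{N_0}$. The map $z\mapsto(1-2^{-b}z)^{N_0}$ is $1$-Lipschitz on $[0,2^b]$ and equals $e^{-a}+O(2^{-b})$ at $z=1$. Since $\E|\theta-1|=O(b/\sqrt m)$ by Fact~\ref{fact:theta}, the claim follows.
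\end{proof}

\subsection{Noise Sensitivity}
Let $(X_t)$ be the stationary continuous-time walk on $\{0,1\}^n$ in which each coordinate flips at rate $1$, and let $\NS_f(t)=\Pr[f(X_0)\neq f(X_t)]$. We have $\NS_f(t)=2\sum_S(1-e^{-2t|S|})\hat f(S)^2$, so $\NS_f$ is nondecreasing and $\NS_f(2t)\leq 2\NS_f(t)$.

\begin{fact}\label{fact:grad}
Let $0<\delta\leq 1/2$ and $G(x)=\E[f(X_\delta)\mid X_0=x]$. Then $\sum_i(G(x^{\oplus i})-G(x))^2\leq 1/\delta$ for every $x$.
\end{fact}
\begin{proof}
Write $G(x)=\E f(x\oplus\zeta)$, where the bits $\zeta_i$ are independent with mean $p=(1-e^{-2\delta})/2\in[\delta/2,1/2]$. Then
\[
G(x^{\oplus i})-G(x)=\frac{1-2p}{p(1-p)}\E[f(x\oplus\zeta)(\zeta_i-p)].
\]
The variables $\zeta_i-p$ are orthogonal with variance $p(1-p)$, and $f(x\oplus\zeta)$ has variance at most $1/4$. By Bessel's inequality the sum is at most $\frac1{4p(1-p)}\leq\frac1\delta$.
\end{proof}

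\section{Proofs}
\subsection{Proof of Lemma~\ref{lem:amp}}
\paragraph{Balancing.}
Define $F$ on $n+2$ variables by
\[
F(0,0,x)=0,\qquad F(1,0,x)=f(x),\qquad F(0,1,x)=1-f(\bar x),\qquad F(1,1,x)=1.
\]
Then $\E F=1/2$ and $\eps(F)\geq\eps(f)/4$, and $F$ is monotone if $f$ is. The three items therefore hold for $f'=T\circ F$, where $T$ is any $(\eps/4,\gamma)$-amplifier. It remains to bound the arity of amplifiers from above and from below.

\paragraph{Constructing an amplifier.}
Let $\E F=1/2$ and $\eps(F)=\eps'\geq\eps$, and let $T$ be monotone. By Lemma~\ref{lem:match}, we may partition the domain of $F$ into violating pairs, which cover a $2\eps'$ fraction of it, and singletons. Products of $k$ parts partition the domain of $T\circ F$. Each product is order-isomorphic to a hypercube, and $T\circ F$ is anti-monotone on it. Let $p$ be the mean of $T\circ F$ on the product that contains a random point. By Fact~\ref{fact:anti},
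\[
\eps(T\circ F)\geq\tfrac12-\E|p-\tfrac12|\geq\tfrac12-\sqrt{\E(p-\tfrac12)^2}.
\]
Draw two independent points from this random product, and let $y,y'\in\{0,1\}^k$ be their vectors of $F$-values. Then $y$ is uniform, $y'$ is obtained by flipping each bit independently with probability $\eps'$, and
\begin{equation}\label{eq:stab}
\E(p-\tfrac12)^2=\E\big[(T(y)-\tfrac12)(T(y')-\tfrac12)\big].
\end{equation}
By its Fourier expansion, the right side is nonincreasing in $\eps'\in[0,1/2]$. So it suffices to find a monotone $T$ for which it is at most $\gamma^2$ when $\eps'=\eps$.

Take $b=\lceil\ln(2/\gamma^2)/\eps\rceil$ and $k=\lceil4b^2/\gamma^2\rceil$. Let $T(y)=D(\bar y)$, where $D$ is a random DNF on $k$ variables of width $b$ and density $\ln 2$. For fixed $y,y'$, write $\theta_1=\theta(\bar y)$, $\theta_2=\theta(\bar y')$ and $\theta_3=\theta(\bar y\vee\bar y')$. The probability that $T(y)=T(y')=0$ is $2^{-\theta_1-\theta_2+\theta_3}$, so
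\begin{align*}
\E_T\big[(T(y)-\tfrac12)(T(y')-\tfrac12)\big]
&=(2^{-\theta_1}-\tfrac12)(2^{-\theta_2}-\tfrac12)+2^{-\theta_1-\theta_2+\theta_3}(1-2^{-\theta_3})\\
&\leq|\theta_1-1|\,|\theta_2-1|+\theta_3.
\end{align*}
Now average over $y,y'$. Since $\E\theta_3=(1-\eps)^b$, Cauchy--Schwarz and Fact~\ref{fact:theta} bound the expectation of~\eqref{eq:stab} over $T$ by $e^{b^2/k}-1+e^{-\eps b}\leq\gamma^2$. Some choice of $T$ is therefore an amplifier.

\paragraph{Optimality.}
Let $T$ be an $(\eps,\gamma)$-amplifier of arity $k$. Choose $j$ with $2\eps\leq2^{-j}<4\eps$, and let $F(x)=x_1\oplus(x_2\wedge\dots\wedge x_{j+1})$. Then $\E F=1/2$ and $\eps(F)\geq\eps$. On a random input to $T\circ F$, let $y$ be the vector of $F$-values of the blocks and $z$ the vector of their first bits. These are uniform and $\rho$-correlated, where $\rho\geq1-8\eps\geq e^{-16\eps}$.

Put $A=2T-1$ and $d=\ln(1/\gamma)/(32\eps)$. As $T(z)$ is a monotone function of the input,
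\[
2\gamma\geq\E[A(y)A(z)]=\sum_S\rho^{|S|}\hat A(S)^2\geq\sqrt\gamma\,\|A^{\leq d}\|_2^2.
\]
So $\|A^{\leq d}\|_2\leq1/4$ for small $\gamma$, and in particular $k>d$. Let $\chi(y)=\max(0,1-||y|-k/2|/\sqrt k)$ and $H=\chi A$. Then $1/2\leq\E\chi=\langle A,H\rangle\leq1/4+\|H^{>d}\|_2$, and hence
\begin{equation}\label{eq:energy}
\frac14\sum_i\E_y\big(H(y)-H(y^{\oplus i})\big)^2=\sum_S|S|\hat H(S)^2\geq\frac d{16}.
\end{equation}
Let $\phi(l)=\E[T(y)\mid|y|=l]$, $l_-=\lfloor k/2-\sqrt k\rfloor$ and $l_+=\lceil k/2+\sqrt k\rceil$. Edges on which $T$ is constant contribute at most $1/4$ to the left side of~\eqref{eq:energy}. The edges between levels $l$ and $l+1$ are an $O(1/\sqrt k)$ fraction of all edges, and by monotonicity $T$ changes on a $\phi(l+1)-\phi(l)$ fraction of them. As $\chi$ vanishes outside $(l_-,l_+)$, we conclude that $\phi(l_+)-\phi(l_-)=\Omega(d/\sqrt k)$.

The function $\Psi(l)=\Pr[|z|>k/2\mid|y|=l]$ is nondecreasing, and Chebyshev's inequality gives $\Psi(l_+)\geq2/3$ and $\Psi(l_-)\leq1/3$. Let $l,l'$ be independent copies of $|y|$. With constant probability $l\geq l_+$ and $l'\leq l_-$, so Fact~\ref{fact:cov} yields
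\[
\gamma\geq\Cov\big(T(y),1_{|z|>k/2}\big)=\tfrac12\E\big[(\phi(l)-\phi(l'))(\Psi(l)-\Psi(l'))\big]=\Omega(d/\sqrt k).
\]
Thus $k=\Omega(d^2/\gamma^2)$, as required.\hfill\qedsymbol

\subsection{Proof of Theorem~\ref{thm:main}: The Lower Bound}
Adding a dummy variable preserves the distance from monotonicity, so we may assume that $n=2m$. Set
\[
L=\sqrt{n\ln(1/\gamma)},\qquad R=\frac n{L\ln^2n}\leq\frac{\sqrt n}{\ln^2n}.
\]

\begin{prop}\label{prop:lb}
There are absolute constants $\beta_0,c\in(0,1)$ with the following property. Let $n^{-1/3}\leq\beta\leq\beta_0$, let $b=\lceil4\log_2(1/\beta)\rceil$, and let $q$ be an integer with $20\leq q\leq c\beta R/b$. If either
\[
\text{(a)}\quad\beta\leq\gamma/8\qquad\text{or}\qquad\text{(b)}\quad q\leq c/\beta,
\]
then $Q(n,1/2-\gamma)>q$.
\end{prop}

This implies the lower bound in Theorem~\ref{thm:main}. Case (b) with $\beta=R^{-1/2}$ gives $\Omega(\sqrt R/\ln n)$ for every $\gamma$. (If this choice leads to $\beta>\beta_0$ or $q<20$, the claimed bound is $O(1)$ and is trivial.) This is the second term of the theorem, and it dominates the first up to logarithmic factors when $\gamma<n^{-1/4}$. For $\gamma\geq n^{-1/4}$, case (a) with $\beta=\min(\beta_0,\gamma/8)$ gives $\Omega(\gamma R/\ln(1/\gamma))=\tilde\Omega(\gamma\sqrt n)$.

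We now prove the proposition. The constants hidden in $O(\cdot)$ below do not depend on $c$.

\subsubsection{Cells}
Let $U=\{u\in\{0,1\}^m:||u|-m/2|\leq L\}$. By Hoeffding's inequality, $U$ misses at most a $2\gamma^4\leq\gamma/2$ fraction of $\{0,1\}^m$. Put
\[
\lambda=8\ln n,\qquad w=\Big\lfloor\frac{\beta m}{4\lambda L}\Big\rfloor=\Big\lfloor\frac{\beta R\ln n}{64}\Big\rfloor,\qquad r=\frac{4m\ln n}w.
\]
Since $\beta R\geq20$, we have $w\geq1$ and $4L\leq r\leq256n/(\beta R)$.

A clause is a tuple in $[m]^w$, viewed as the OR of the corresponding variables. A \emph{cell} is the AND of the clauses in a Poisson process on $[m]^w$ with uniform intensity of total mass $\lambda2^w$. It is a random monotone function $h\colon\{0,1\}^m\to\{0,1\}$, and we denote its law by $\mathcal H$.

\begin{lemma}\label{lem:cell}
Let $u\in U$ and $h\sim\mathcal H$.
\begin{enumerate}
\item We have $e^{-\lambda-\beta}\leq\Pr[h(u)=1]\leq e^{-\lambda+\beta}$.
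\item Let $P,N\subseteq U$, where $|P|\leq n/2$ and $|u\oplus u'|\geq r$ for all $u'\in P$. Then, whenever the conditioning is possible,
\[
\Pr\big[h(u)=1\ \big|\ h|_P\equiv1,\ h|_N\equiv0\big]\leq n^{-3}.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
The clauses falsified by $u$ have mass $\lambda(u)=\lambda(2-2|u|/m)^w$, and $\Pr[h(u)=1]=e^{-\lambda(u)}$. As $2wL/m\leq1$, we have $|\lambda(u)-\lambda|\leq4\lambda wL/m\leq\beta$. This proves the first item.

Let $u'\in P$. The weights of $u$ and $u'$ differ by at most $2L\leq r/2$, so at least $r/4$ zeros of $u$ are ones of $u'$. Among the clauses falsified by $u$, the fraction also falsified by $u'$ is thus at most $(1-r/(4m))^w\leq1/n$. Hence the clauses falsified by $u$ and by no point of $P$ have mass at least $\lambda(u)/2\geq3\ln n$.

Conditioning on $h|_P\equiv1$ removes the clauses falsified by points of $P$ and does not affect the other multiplicities. Under this conditioning, $h(u)=1$ has probability at most $n^{-3}$. This event is decreasing in the remaining multiplicities, while the event $h|_N\equiv0$ is increasing in them. The second item follows from Harris's inequality.
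\end{proof}

\subsubsection{The Hard Distributions}
For each $i\in[m]$, toss a fair coin to decide which of $x_{2i-1},x_{2i}$ is called $u_i$ and which is called $v_i$. We call this the \emph{split}, and write $x=(u,v)$. When $u\notin U$, all of the functions below take the value $1_{|u|>m/2}$. We now define them for $u\in U$.

Let $\nu=(e^{\lambda-2\beta}\ln2)\cdot\mathcal H$. By Lemma~\ref{lem:cell},
\[
a(u):=\nu\{h:h(u)=1\}\in[e^{-3\beta}\ln2,\ e^{-\beta}\ln2].
\]
Let $\Pi_0$ be a Poisson process of cells with intensity $\nu$. Let $\Pi$ be a Poisson process of pairs $(h,B)$, whose intensity is $2^b$ times the product of $\nu$ and the uniform distribution on $b$-subsets of $[m]$. Define
\[
\fy(u,v)=\bigvee_{h\in\Pi_0}h(u),\qquad\qquad\fn(u,v)=\bigvee_{(h,B)\in\Pi}h(u)\wedge1_{v_B=0}.
\]
The function $\fy$ is always monotone. For fixed $u\in U$, the restriction $\fn(u,\cdot)$ is a random DNF of width $b$ and density $a(u)$.

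Next, for each $u\in U$ draw an independent random DNF $D_u$ of width $b$ and density $e^\beta\ln2-a(u)\leq4\beta$. Set $f^+(u,\cdot)=\fn(u,\cdot)\vee D_u$, which is a random DNF of density $e^\beta\ln2$. Call $u\in U$ \emph{good} if
\[
\tfrac12-3\beta\leq\E_v\fn(u,v)\leq\tfrac12\leq\E_vf^+(u,v),
\]
and \emph{bad} otherwise. For small $\beta_0$, the value $1-e^{-a}$ lies in $[\frac12-2\beta,\frac12-\frac\beta4]$ at $a=a(u)$, and is at least $\frac12+\frac\beta4$ at $a=e^\beta\ln2$. Apply Fact~\ref{fact:conc} with $t=\beta/10$, recalling that $\beta\geq n^{-1/3}$ and $2^b\geq\beta^{-4}$. For every $u\in U$ we get
\begin{equation}\label{eq:bad}
\Pr[u\text{ is bad}]\leq8\exp(-\beta^{-2}/400)\leq e^{-1/\beta}.
\end{equation}

Finally, we define $f^*$. For good $u$, let $f^*(u,\cdot)$ be an anti-monotone function of mean exactly $1/2$ with $\fn(u,\cdot)\leq f^*(u,\cdot)\leq f^+(u,\cdot)$. One is obtained by adding the missing ones of $f^+(u,\cdot)$ to $\fn(u,\cdot)$ one at a time, in order of increasing weight. For bad $u$, let $f^*(u,v)=1-v_1$.

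\begin{lemma}\label{lem:far}
We always have $\eps(f^*)\geq1/2-\gamma$. In case (a), $\eps(\fn)\geq1/2-\gamma$ with probability at least $0.99$.
\end{lemma}
\begin{proof}
The distance of a function from monotonicity is at least the average distance of its restrictions to a fixed $u$. Fact~\ref{fact:anti} therefore gives $\eps(f^*)\geq(1-\gamma/2)/2$. By~\eqref{eq:bad} and Markov's inequality, with probability at least $0.99$ the bad points form at most a $\beta$ fraction of $\{0,1\}^m$. In that event $\eps(\fn)\geq(1-\gamma/2-\beta)(1/2-3\beta)$, which is at least $1/2-\gamma$ in case (a).
\end{proof}

\subsubsection{Indistinguishability}
Fix a deterministic decision tree of depth at most $q$. It contains fewer than $2^q$ query points. Call the split \emph{typical} if any two of these points $(u,v),(u',v')$ satisfy
\begin{equation}\label{eq:typ}
\big||u|-|v|\big|\leq\sqrt{nq}\qquad\text{and}\qquad|v\oplus v'|\leq3|u\oplus u'|+4q.
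\end{equation}
For one point, the first inequality fails with probability at most $2e^{-q}$ by Hoeffding's inequality. For one pair of points, $Z=|v\oplus v'|-3|u\oplus u'|$ is a sum of $m$ independent terms. Each term is $0$, or $-2$, or uniform on $\{1,-3\}$. Hence $\E e^{Z/2}\leq1$, and the second inequality fails with probability at most $e^{-2q}$. As $q\geq20$, a union bound shows that the split is typical with probability at least $0.99$.

\begin{lemma}\label{lem:ind}
Condition on a typical split. The distributions of the leaf reached on $\fy$ and on $\fn$ are within total variation distance $O(c)+o(1)$. In case (b), the same holds for $\fy$ and $f^*$.
\end{lemma}
\begin{proof}
A query with $u\notin U$ has the same fixed answer under all of the distributions, so we may remove such queries from the tree. By~\eqref{eq:typ}, every remaining query has $||v|-m/2|\leq L+\sqrt{nq}$. Since $qb\leq R$, Fact~\ref{fact:theta} gives
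\begin{equation}\label{eq:thetaclose}
\sqrt q\,|\theta(v)-1|=O\Big(\frac{qbL}n+\frac{qb}{\sqrt n}\Big)=o(1).
\end{equation}
In particular $\theta(v)\leq2$. Also, $v$ has at least $m/3$ zeros.

Call two queries $(u,v),(u',v')$ \emph{near} if $|u\oplus u'|<r$. If they are near, then by~\eqref{eq:typ} a uniformly random $b$-subset of any given set of at least $m/3$ coordinates meets the support of $v\oplus v'$ with probability at most
\begin{equation}\label{eq:xi}
\xi:=\frac{3b(3r+4q)}m,\qquad\text{where}\qquad q\xi=O\Big(\frac{qb}{\beta R}+\frac{q^2b}n\Big)=O(c)+o(1).
\end{equation}

\paragraph{A hybrid run.}
We use $\Pi$ to answer the queries $x^1=(u^1,v^1),x^2=(u^2,v^2),\dots$ of the tree in the following way. At time $i$, let
\[
H_i=\{h:\ h(u^i)=1\text{ and }h(u^j)=0\text{ for all }j<i\}.
\]
We \emph{adopt} all pairs of $\Pi$ in the set $E_i=\{(h,B):h\in H_i,\ v^i_B=0\}$. We answer $1$ if some pair adopted so far has $h(u^i)=1$, and we answer $0$ otherwise.

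The sets $E_i$ are disjoint, and each is determined by the cells adopted earlier. As the multiplicities in $\Pi$ are independent, we have the following.
\begin{itemize}
\item[(i)] Given the past, the cells adopted at time $i$ form a Poisson process on $H_i$ with intensity $\theta(v^i)\nu$.
\item[(ii)] Given all adopted cells and their adoption times, which determine the run, their sets $B$ are independent. A set adopted at time $i$ is a uniform $b$-subset of the zeros of $v^i$.
\item[(iii)] Given the run, the pairs that are never adopted form a Poisson process on the complement of $\bigcup_iE_i$, with the original intensity.
\end{itemize}

The run on $\fy$ has the same description, with $\Pi_0\cap H_i$ adopted at time $i$. The only change in (i) is that the intensity is $\nu$. The Kullback--Leibler divergence between the two processes in one step is $\nu(H_i)(\theta\ln\theta-\theta+1)\leq(\theta-1)^2$, where $\theta=\theta(v^i)$ and we used $\nu(H_i)\leq a(u^i)\leq1$. By~\eqref{eq:thetaclose}, the chain rule and Pinsker's inequality, the hybrid run and the run on $\fy$ are within total variation distance $o(1)$.

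It remains to show that, except with probability $O(c)+o(1)$, all hybrid answers agree with $\fn$ and, in case (b), with $f^*$.

\paragraph{Answers equal to $1$.}
Generate the hybrid run lazily. At time $i$, reveal the number of newly adopted cells. These cells are independent samples from $\mathcal H$ conditioned on $H_i$. If there is at least one, call the first of them the \emph{witness} of query $i$. Otherwise go through the earlier cells in a fixed order, revealing $h(u^i)$ until a value $1$ appears, and call that cell, if there is one, the witness. The answer is $1$ exactly when there is a witness.

Given everything revealed so far, the adopted cells are independent. Each is distributed as $\mathcal H$ conditioned on an event $h|_P\equiv1$, $h|_N\equiv0$. Here $P$ comes from the query at which the cell was adopted and the queries of which it was the witness. By Lemma~\ref{lem:cell}, if $x^i$ is near none of these queries, then the revealed value is $1$ with probability at most $n^{-3}$. The expected number of adopted cells is at most $2q$, so the expected number of revealed values is at most $2q^2$. Therefore, except with probability $2q^2n^{-3}=o(1)$, the following holds. Whenever the witness of $x^i$ was adopted before time $i$, the query $x^i$ is near some $x^{j(i)}$ with $j(i)<i$, at which the same cell was adopted or was the witness.

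Assume this, and fix the revealed data and the indices $j(i)$. By (ii) and~\eqref{eq:xi}, except with probability $q\xi$, for every such $i$ the set $B$ of the witness avoids the support of $v^i\oplus v^{j(i)}$. We have $v_B=0$ at the time of adoption. By induction on $i$, it follows that $v^i_B=0$ for the witness of every query $i$. Hence $\fn(x^i)=1$ whenever the hybrid answer is $1$.

\paragraph{Answers equal to $0$.}
Condition on the run. Suppose that the $i$th answer is $0$ but $\fn(x^i)=1$. Then some pair $(h,B)$ that is never adopted has $h(u^i)=1$ and $v^i_B=0$. Let $t=t(h)\leq i$ be the index with $h\in H_t$. As the pair was not adopted, $v^t_B\neq0$, and so $B$ meets the support of $v^t\oplus v^i$.

The pairs with $h(u^i)=1$ and $v^i_B=0$ have total intensity $a(u^i)\theta(v^i)\leq2$. Under the normalized intensity, $h$ and $B$ are independent, $h$ has law $\mathcal H$ conditioned on $h(u^i)=1$, and $B$ is a uniform $b$-subset of the zeros of $v^i$. By Lemma~\ref{lem:cell} with $P=\{u^i\}$ and $N=\emptyset$, the query $x^{t(h)}$ is near $x^i$ except with probability $qn^{-3}$. When it is near, $B$ meets the support of $v^t\oplus v^i$ with probability at most $\xi$. By (iii), the probability that some answer $0$ disagrees with $\fn$ is at most $2q(qn^{-3}+\xi)=O(c)+o(1)$.

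\paragraph{Passing to $f^*$.}
Assume (b). The functions $D_u$ are independent of the hybrid run. So the probability that $D_{u^i}(v^i)=1$ for some $i$ is at most $q\cdot4\beta\cdot2\leq8c$. By~\eqref{eq:bad}, the probability that some query point of the tree has a bad $u$ is at most $2^qe^{-1/\beta}\leq2^qe^{-q/c}=O(c)$. If neither event occurs, then $f^*(x^i)=\fn(x^i)$ for all $i$.
\end{proof}

Choose $c$ small enough. Averaging over the split, no deterministic tree of depth $q$ distinguishes $\fy$ from $\fn$ in case (a), or from $f^*$ in case (b), with advantage more than $0.1$. The same then holds for randomized algorithms. By Lemma~\ref{lem:far}, a $(1/2-\gamma)$-tester has advantage at least $1/3-0.01$. This proves Proposition~\ref{prop:lb}.\hfill\qedsymbol

\subsection{Proof of Theorem~\ref{thm:main}: The Upper Bound}
The tester combines two tests. Each rejects only on seeing a violating pair, so the error is one-sided. Both tests use the parameters
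\[
\delta=\begin{cases}(n^{1/4}+\gamma\sqrt n)^{-2}\ln^{-8}n&\text{if }\gamma\geq n^{-4},\\[2pt]\frac14\sqrt{\ln(1/\gamma)/n}&\text{if }\gamma<n^{-4},\end{cases}
\qquad\qquad\eta=\frac{\sqrt\delta}{\ln^3n}.
\]
In both cases $n^{-2}\leq\delta\leq1/4$ and $\eta\geq n^{-2/3}$, and $1/\eta=\tilde O\big(\gamma\sqrt n+(n/\ln(1/\gamma))^{1/4}\big)$.

\subsubsection{The Pair Test}
Choose $x$ uniformly, and obtain $y$ by turning each zero of $x$ into a one independently with probability $\delta$. Reject if $f(x)>f(y)$.

\begin{lemma}\label{lem:pair}
If $\eps(f)\geq1/2-\gamma$, then either the pair test rejects with probability at least $\eta$, or $\NS_f(\delta)\leq6\eta$.
\end{lemma}
\begin{proof}
We first show that $\E f(y)-\E f(x)\leq\eta$. With respect to the uniform measure, $y$ has the increasing density $\varphi(z)=\prod_i(1+\delta(2z_i-1))$, and $\E f(y)-\E f(x)=\Cov(f,\varphi)$. Writing $\Sigma(z)=2|z|-n$, we have
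\[
\delta\Sigma(z)-\delta^2n\leq\ln\varphi(z)\leq\delta\Sigma(z).
\]
Let $\kappa=\delta^2n+\delta\sqrt{2n\ln n}$, and let $\psi$ be $\varphi$ clipped to the interval $[e^{-\kappa},e^\kappa]$. Since $\E\Sigma(y)=\delta n$ and $\E\Sigma(x)=0$, Hoeffding's inequality gives
\[
\E|\varphi-\psi|\leq\Pr[\varphi(y)>e^\kappa]+\Pr[\varphi(x)<e^{-\kappa}]\leq2/n.
\]
By Fact~\ref{fact:cov}, $\Cov(f,\varphi)\leq\gamma(e^\kappa-e^{-\kappa})+2/n$. If $\gamma\geq n^{-4}$, then $\kappa=O(\delta\sqrt{n\ln n})=o(1)$, and the first term is $O(\gamma\delta\sqrt{n\ln n})=O(\sqrt\delta\ln^{-3.5}n)=o(\eta)$. If $\gamma<n^{-4}$, then $\kappa\leq\frac14\ln(1/\gamma)$, and the first term is at most $\gamma^{3/4}\leq n^{-3}$. In both cases $\Cov(f,\varphi)\leq\eta$.

Now suppose that the test rejects with probability less than $\eta$. Then
\[
\Pr[f(x)\neq f(y)]=\E f(y)-\E f(x)+2\Pr[f(x)>f(y)]\leq3\eta.
\]
Let $x'$ be a conditionally independent copy of $x$ given $y$, so that $\Pr[f(x)\neq f(x')]\leq6\eta$. The points $x,x'$ are uniform, and they differ in each coordinate independently with probability $\delta/(1+\delta)$. So $(x,x')$ is distributed as $(X_0,X_t)$, where $e^{-2t}=\frac{1-\delta}{1+\delta}\leq e^{-2\delta}$. Hence $\NS_f(\delta)\leq\NS_f(t)\leq6\eta$.
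\end{proof}

\subsubsection{The Bisection Test}
Let $\mathcal T=\{\delta,2\delta,4\delta,\dots\}\cap(0,1]$ and $\ell=\lceil\log_2n\rceil$. Choose $\tau\in\mathcal T$ uniformly, and sample the walk $(X_t)$ on $[0,\tau]$. If $f(X_0)=f(X_\tau)$, accept. Otherwise halve the time interval $\ell$ times, always keeping the half at whose ends $f$ takes different values. Reject if the points at the ends of the final interval form a violating pair. The test makes $O(\log n)$ queries.

\begin{lemma}\label{lem:bisect}
If $\eps(f)\geq1/4$ and $\NS_f(\delta)\leq6\eta$, then the bisection test rejects with probability $\Omega(\sqrt\delta/\log n)$.
\end{lemma}
\begin{proof}
Fix $\tau\in\mathcal T$. A \emph{slot} is one of the $2^\ell$ dyadic subintervals of $[0,\tau]$ of length $\Delta=\tau2^{-\ell}\leq1/n$. The \emph{ancestors} of a slot are the $\ell$ larger dyadic intervals that contain it. Choose a slot uniformly, and condition the walk to be at $x$ at the left end of the slot. Let $\pi_\tau(x)$ be the probability that $f$ differs from $f(x)$ at the left end of some ancestor. By reversibility of the walk, the same definition with right ends gives the same quantity.

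Call $x$ \emph{$\tau$-persistent} if $\pi_\tau(x)\leq1/4$. Since $\E_x\pi_\tau(x)\leq\ell\,\NS_f(\tau)$,
\begin{equation}\label{eq:pers}
\Pr_x[x\text{ is not $\tau$-persistent}]\leq4\ell\,\NS_f(\tau)\leq24\ell\eta\,\tau/\delta.
\end{equation}

Consider a violating edge $x<y$ whose endpoints are both $\tau$-persistent. For each slot, the walk is at $x$ at its left end and at $y$ at its right end with the same probability, which is at least $2^{-n}\Delta e^{-n\Delta}\geq2^{-n}\Delta/e$. The bisection then ends in this slot, provided that $f$ equals $f(x)$ at the left ends of all ancestors and $f(y)$ at their right ends. By the Markov property, this condition fails with probability at most $\pi_\tau(x)+\pi_\tau(y)\leq1/2$ on average over the slots. Summing over the slots, we get
\begin{equation}\label{eq:find}
\Pr\big[\text{the bisection ends at }(x,y)\ \big|\ \tau\big]\geq\frac{\tau2^{-n}}{2e}.
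\end{equation}

\paragraph{Assigning the edges.}
Let $G$ be as in Fact~\ref{fact:grad}. Call $x$ \emph{stable} if it is $\delta$-persistent and $|G(x)-f(x)|<1/3$. As $\E|G-f|=\NS_f(\delta)$, Markov's inequality and~\eqref{eq:pers} show that an $O(\eta\log n)$ fraction of the points are unstable. For stable $x$, let $\tau(x)$ be the largest $\tau\in\mathcal T$ such that $x$ is persistent at all scales in $\mathcal T$ up to $\tau$. For unstable $x$, put $\tau(x)=0$.

Assign every edge of the hypercube to an endpoint with the smaller value of $\tau(\cdot)$, breaking ties in a fixed way. For a Boolean function $g$, let $s_g(x)$ be the number of violating edges of $g$ assigned to $x$. If an edge is assigned to a stable $x$, then both of its endpoints are stable and $\tau(x)$-persistent. By~\eqref{eq:find}, the test rejects with probability at least
\begin{equation}\label{eq:rej}
\frac{\E_x[s_f(x)\tau(x)]}{2e|\mathcal T|}.
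\end{equation}
If $x$ is stable, then either $\tau(x)=\max\mathcal T>1/2$ or $x$ is not $2\tau(x)$-persistent. So~\eqref{eq:pers} gives
\begin{equation}\label{eq:inv}
\E_x\big[1_{x\text{ stable}}/\tau(x)\big]\leq2+48\ell|\mathcal T|\eta/\delta=O(1/\sqrt\delta).
\end{equation}

\paragraph{Discarding the unstable points.}
Choose $t$ uniformly from $[1/3,2/3]$, and let $g_t=1_{G>t}$. This function agrees with $f$ on all stable points. Hence $\eps(g_t)\geq1/5$, and $s_{g_t}(x)=s_f(x)$ for every stable $x$.

For any $x$, the function $g_t$ can change along the $i$th edge at $x$ only if $|G(x^{\oplus i})-G(x)|\geq|t-G(x)|$. By Fact~\ref{fact:grad}, this gives $s_{g_t}(x)\leq\min\big(n,\ \delta^{-1}(t-G(x))^{-2}\big)$. Therefore
\[
\E_t\sqrt{s_{g_t}(x)}\leq\frac6{\sqrt\delta}\int_0^1\min(\sqrt n,1/z)\,dz=O\Big(\frac{\log n}{\sqrt\delta}\Big).
\]
The unstable points thus contribute $O(\eta\log^2n/\sqrt\delta)=o(1)$ to $\E_t\E_x\sqrt{s_{g_t}(x)}$. By Theorem~\ref{thm:kms} the whole expectation is $\Omega(1)$, so
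\[
\E_x\big[1_{x\text{ stable}}\sqrt{s_f(x)}\big]=\Omega(1).
\]
Cauchy--Schwarz and~\eqref{eq:inv} now give $\E_x[s_f(x)\tau(x)]=\Omega(\sqrt\delta)$. Substituting this into~\eqref{eq:rej}, and using $|\mathcal T|=O(\log n)$, proves the lemma.
\end{proof}

The tester runs the pair test $O(1/\eta)$ times and the bisection test $O(\log n/\sqrt\delta)$ times, and rejects if any run rejects. If $\eps(f)\geq1/2-\gamma\geq1/4$, then by Lemmas~\ref{lem:pair} and~\ref{lem:bisect} it rejects with probability at least $2/3$. It makes $O(1/\eta)$ queries in total, which completes the proof of Theorem~\ref{thm:main}.\hfill\qedsymbol

\begin{thebibliography}{99}
\small
\bibitem{BB} A.~Belovs and E.~Blais. A polynomial lower bound for testing monotonicity. In \emph{STOC}, 2016.
\bibitem{Bou} J.~Bourgain. On the distribution of the Fourier spectrum of Boolean functions. \emph{Israel J. Math.}, 131, 2002.
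\bibitem{CS} D.~Chakrabarty and C.~Seshadhri. An $o(n)$ monotonicity tester for Boolean functions over the hypercube. \emph{SIAM J. Comput.}, 45(2), 2016.
\bibitem{CS19} D.~Chakrabarty and C.~Seshadhri. Adaptive Boolean monotonicity testing in total influence time. In \emph{ITCS}, 2019. arXiv:1801.02816.
\bibitem{CCCPS} M.~Chen, X.~Chen, H.~Cui, W.~Pires, and J.~Stockwell. Boolean function monotonicity testing requires (almost) $n^{1/2}$ queries. arXiv:2511.04558, 2025.
\bibitem{CDLNS} X.~Chen, A.~De, Y.~Li, S.~Nadimpalli, and R.~A. Servedio. Mildly exponential lower bounds on tolerant testers for monotonicity, unateness, and juntas. In \emph{SODA}, 2024.
\bibitem{CDST} X.~Chen, A.~De, R.~A. Servedio, and L.-Y. Tan. Boolean function monotonicity testing requires (almost) $n^{1/2}$ non-adaptive queries. In \emph{STOC}, 2015.
\bibitem{CST} X.~Chen, R.~A. Servedio, and L.-Y. Tan. New algorithms and lower bounds for monotonicity testing. In \emph{FOCS}, 2014.
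\bibitem{CWX} X.~Chen, E.~Waingarten, and J.~Xie. Beyond Talagrand functions: new lower bounds for testing monotonicity and unateness. In \emph{STOC}, 2017.
\bibitem{FLNRRS} E.~Fischer, E.~Lehman, I.~Newman, S.~Raskhodnikova, R.~Rubinfeld, and A.~Samorodnitsky. Monotonicity testing over general poset domains. In \emph{STOC}, 2002.
\bibitem{GGLRS} O.~Goldreich, S.~Goldwasser, E.~Lehman, D.~Ron, and A.~Samorodnitsky. Testing monotonicity. \emph{Combinatorica}, 20(3), 2000.
\bibitem{Har} T.~E. Harris. A lower bound for the critical probability in a certain percolation process. \emph{Proc. Cambridge Philos. Soc.}, 56, 1960.
\bibitem{KMS} S.~Khot, D.~Minzer, and M.~Safra. On monotonicity testing and Boolean isoperimetric-type theorems. \emph{SIAM J. Comput.}, 47(6), 2018.
\bibitem{KO} G.~Kindler and R.~O'Donnell. Gaussian noise sensitivity and Fourier tails. In \emph{CCC}, 2012.
\bibitem{Min} D.~Minzer. A distance amplification lemma for monotonicity. arXiv:2512.13566, 2025.
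\bibitem{MO} E.~Mossel and R.~O'Donnell. On the noise sensitivity of monotone functions. \emph{Random Structures Algorithms}, 23(3), 2003.
\bibitem{OD} R.~O'Donnell. Hardness amplification within NP. \emph{J. Comput. System Sci.}, 69(1), 2004.
\bibitem{PRW} R.~K.~S. Pallavoor, S.~Raskhodnikova, and E.~Waingarten. Approximating the distance to monotonicity of Boolean functions. \emph{Random Structures Algorithms}, 60(2), 2022. arXiv:1911.06924.
\bibitem{Tal} M.~Talagrand. How much are increasing sets positively correlated? \emph{Combinatorica}, 16(2), 1996.
\end{thebibliography}
\end{document}
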